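\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\textup{Var}}
\begin{document}

\title{Subdiffusive fluctuations for directed paths\\ with random signs and phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Sums over directed paths with random signs or phases describe the tunnelling of strongly localised electrons. Early studies disagreed on whether the logarithm of such a sum fluctuates like a random walk, or much less. We prove that the fluctuations are subdiffusive. The result holds in every dimension, for all i.i.d.\ complex weights with a H\"older continuous law and a finite fractional moment. With overwhelming probability, the logarithm of the modulus of the sum over paths of length $n$ lies within $\sqrt n\exp(-c\sqrt{\log n})$ of a linear function of $n$. The endpoint may be free or fixed at the origin. The gain exceeds every power of $\log n$, but it is not a power of $n$.
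\end{abstract}

\section{Introduction}

The free energy of a directed polymer is built from $n$ independent layers of disorder, and the first guess is that it fluctuates on the scale $\sqrt n$. For positive weights this guess is known to be too large. The proofs treat the partition function as a competition between paths. They use that its derivatives are probabilities, and that removing paths can only decrease it.

Neither property survives when the paths interfere. Sums of this kind were introduced by Nguyen, Spivak and Shklovskii~\cite{nss} as a model of hopping conduction, and they also govern high-temperature correlations in spin glasses; see~\cite{bls}. In the plane, Medina, Kardar, Shapir and Wang~\cite{mksw} predicted fluctuations of order $n^{1/3}$, as for positive weights. Zhang~\cite{zhang} argued that interference changes the answer to $n^{1/2}$. Later simulations favour the first prediction~\cite{gelfand,mk}, but we know of no proof that the fluctuations are $o(\sqrt n)$. The aim of this paper is to give one, for a large class of weights and in every dimension.

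\subsection{Model description}

Fix $d\ge1$, and let $\xi(t,x)$, for integers $t\ge0$ and $x\in\Z^d$, be independent copies of a complex random variable $\xi$. The weights $\xi(t,\cdot)$ form \emph{layer} $t$. For $s\le t$ set
$$
Z_{s,t}(x,y):=\sum_{\gamma}\prod_{u=s+1}^t\xi(u,\gamma_u),
$$
where the sum runs over nearest-neighbour paths with $\gamma_s=x$ and $\gamma_t=y$. We study the point-to-line sum $Z_n:=\sum_yZ_{0,n}(0,y)$ and, for even $n$, the point-to-point sum $Z_{0,n}(0,0)$. For $d=1$ the latter is the tunnelling amplitude between opposite corners of a square.

We assume that there are $a\in(0,1]$ and $C<\infty$ such that
\begin{equation}\label{eq:H}
\E|\xi|^a<\infty\quad\text{and}\quad\sup_{z\in\mathbb C}\PP(|\xi-z|\le\varepsilon)\le C\varepsilon^a\quad\text{for all }\varepsilon>0.
\end{equation}
This covers uniform phases $e^{i\phi}$, uniform phases with an independent log-normal modulus, and real Gaussian weights. It also covers the weights $1/V$, with $V$ uniform on $[-1,1]$, which arise in the forward-scattering approximation of the Anderson model. We do not assume that the law is symmetric, or that modulus and phase are independent.

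\subsection{Main results}

Let $\varepsilon_n:=\exp(-\sqrt{\log n}/100)$. Our first result concerns the free endpoint.

\begin{theorem}\label{th:line}
Assume~\eqref{eq:H}. There is $\mu\in\mathbb R$ such that for every $p<\infty$ there is $C_p<\infty$ with
$$
\PP\big(\big|\log|Z_n|-\mu n\big|>\varepsilon_n\sqrt n\big)\le C_pn^{-p}\quad\text{for all }n\ge1.
$$
\end{theorem}

The second result gives the same bound for the tunnelling amplitude.

\begin{theorem}\label{th:point}
Assume~\eqref{eq:H}. For even $n$, Theorem~\ref{th:line} holds with $Z_{0,n}(0,0)$ in place of $Z_n$, and with the same $\mu$.
\end{theorem}

All moments of these logarithms grow at most polynomially (see Section~\ref{sec:sums}). Hence, for $Z$ equal to either sum,
$$
\Var\big(\log|Z|\big)\le Cn\,e^{-\sqrt{\log n}/50}\quad\text{and}\quad\big|\E\log|Z|-\mu n\big|\le C\varepsilon_n\sqrt n.
$$
In particular the variance is not of order $n$, nor of order $n/(\log n)^b$ for any $b$.

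\subsection{Method of proof}

Cut time into slabs of length $\ell$, and group $K$ consecutive slabs into a window. The variance created by resampling a window is at most one half of the sum of the variances created by its slabs, plus a first-order term. That term measures what a single slab predicts when the rest of the window is averaged out. We show that it is smaller than the diffusive order by a power of $K$. The variance per layer is then halved each time $\ell$ is multiplied by $K$. With $\log K$ of order $\sqrt{\log n}$, there is room for order $\sqrt{\log n}$ such steps.

Two facts make the first-order term small. First, shifting a window sideways changes the free energy very little. We prove this by inserting fresh layers, since paths with signs cannot be rerouted one at a time. Second, after a small random perturbation, the dependence on a slab is confined to a strip that is much narrower than the affordable shifts. A quantity that is both local and nearly shift invariant must be small.

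Positivity is replaced by anti-concentration. A path sum is linear in each layer, so by~\eqref{eq:H} it is comparable to its largest part through a single site of that layer. We can afford the resulting powers of $\log n$, because the final gain is larger than all of them.

\subsection{Related results}

Complex weights have been analysed on trees by Cook and Derrida~\cite{cd}, Derrida, Evans and Speer~\cite{des}, and Medina-Espinosa and Moreno Flores~\cite{mm}. These works determine the limiting free energy and its phase diagram.

For positive weights, Benjamini, Kalai and Schramm~\cite{bks} obtained the variance bound $n/\log n$ in first-passage percolation. The closest earlier result to ours is due to Alexander and Zygouras~\cite{az}. For directed polymers with positive weights of suitable laws, they proved concentration on the scale $\sqrt{n/\log n}$, and bounded the error of the mean by $\sqrt{n/\log n}\,\log\log n$. Our theorems apply to positive weights satisfying~\eqref{eq:H} as well, and improve both rates. Basu, Sidoravicius and Sly~\cite{bss} obtained a power saving for rotationally invariant first-passage percolation; see also Armstrong and Bou-Rabee~\cite{ab}. Those models are metrics, and have a symmetry that the lattice lacks.

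Several of our tools are borrowed. Averaging over shifts comes from~\cite{bks}. Lemma~\ref{lma:trap} is the trapezoidal estimate in the dynamical covariance formula of Ahlberg, Deijfen and Sfragara~\cite{ads}, whose Gaussian counterpart is central in~\cite{chatterjee}. Su~\cite{su} applies an equivalent inequality along a hierarchy of blocks. Single-site anti-concentration is used in a similar way in localisation theory~\cite{am}. Stabilising a maximiser by exponential noise is a device of Kalai and Vempala~\cite{kv}. The reflection and doubling arguments for the mean follow Alexander~\cite{alexander}.

\subsection{Future work and outline}

Our bound does not show that the fluctuation exponent is strictly less than $1/2$.

\begin{conjecture}
Under~\eqref{eq:H} there is $c>0$ such that $\Var(\log|Z_n|)=O(n^{1-c})$.
\end{conjecture}

We also do not treat weights with atoms, such as $\xi=\pm1$, for which the sums can vanish.

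Section~\ref{sec:ineq} contains two general inequalities. Section~\ref{sec:sums} collects the basic properties of path sums and reduces the main variance bound to an estimate at one scale. That estimate is proved in Sections~\ref{sec:shift} and~\ref{sec:local}. Theorems~\ref{th:line} and~\ref{th:point} are deduced in Sections~\ref{sec:line} and~\ref{sec:point}.

\section{A refined variance inequality}\label{sec:ineq}

Let $F$ be a square-integrable function of independent layers, and write $\|\cdot\|$ for the $L^2$ norm. For a set $I$ of layers, let $\E_I$ denote integration over these layers, and put
$$
v(I):=\|F-\E_IF\|^2.
$$
Suppose that $W$ is the disjoint union of $I_1,\dots,I_K$, and set $P_{I_i}:=\E_{W\setminus I_i}-\E_W$.

\begin{lemma}\label{lma:trap}
The operators $P_{I_i}$ are orthogonal projections with mutually orthogonal ranges. Moreover $v(W)\le\sum_iv(I_i)$, and
$$
v(W)\le\frac12\sum_{i=1}^Kv(I_i)+\frac12\sum_{i=1}^K\|P_{I_i}F\|^2.
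$$
\end{lemma}

\begin{proof}
The $\E_{I_i}$ are commuting orthogonal projections. So $F$ is the orthogonal sum of the terms $F_\sigma:=\prod_{i\in\sigma}(1-\E_{I_i})\prod_{i\notin\sigma}\E_{I_i}F$, for $\sigma\subseteq\{1,\dots,K\}$, and $P_{I_i}F=F_{\{i\}}$. Let
$$
\mathcal I(t):=\sum_{\sigma\ne\emptyset}|\sigma|(1-t)^{|\sigma|-1}\|F_\sigma\|^2.
$$
This is the total co-influence of~\cite{ads}. We have $\int_0^1\mathcal I=v(W)$, $\mathcal I(0)=\sum_iv(I_i)$ and $\mathcal I(1)=\sum_i\|P_{I_i}F\|^2$. The two bounds follow since $\mathcal I$ is non-increasing and convex.
\end{proof}

We shall also use the Burkholder--Rosenthal inequality, with the constant from~\cite{hitczenko}. For martingale differences $X_i$ with respect to a filtration $(\mathcal F_i)$, and $p\ge2$,
\begin{equation}\label{eq:ros}
\Big\|\sum_iX_i\Big\|_p\le Cp\,\Big\|\Big(\sum_i\E[X_i^2|\mathcal F_{i-1}]\Big)^{1/2}\Big\|_p+Cp\,\Big\|\max_i|X_i|\Big\|_p.
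\end{equation}

\section{Path sums and their costs}\label{sec:sums}

From now on $N$ is a large integer and $\lambda:=(\log N)^3$. All times lie in $[0,2N]$, and only sites in $[-5N,5N]^d$ will matter. Constants depend only on $d$ and the law of $\xi$. We write $(s,t]$ for the layers $s+1,\dots,t$, and set $L_{s,t}(x,y):=\log|Z_{s,t}(x,y)|$, with $\log0=-\infty$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-p})$ for every $p$, uniformly in all other parameters. Polynomially many such events may be intersected. If $X\le t$ w.o.p.\ and the moments of $X$ are polynomially bounded, then $\E[(X-t)_+^2]$ decays faster than any power of $N$. We use this without comment when taking expectations.

\subsection{Cutting and concentration}

A \emph{path sum} is an expression
$$
A=\sum_\gamma f(\gamma_s)\,g(\gamma_t)\prod_{u=s}^t\xi(u,\gamma_u)
$$
with at least one non-zero term, where $f$ and $g$ are deterministic and $f$ is supported in the box above. For instance, if $y$ can be reached from $x$, then $Z_{s,t}(x,y)$ is a path sum over the layers $(s,t]$. A path sum is a non-zero multilinear polynomial in weights without atoms, so $A\neq0$ almost surely. Given layers $u_1<\dots<u_q$ in $[s,t]$, let $A(z_1,\dots,z_q)$ be the part of $A$ coming from paths with $\gamma_{u_i}=z_i$ for all $i$.

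\begin{lemma}\label{lma:sums}
Let $A$ be a path sum.

(a) W.o.p., for all choices of $u_1<\dots<u_q$,
$$
\Big|\log|A|-\max_{z_1,\dots,z_q}\log|A(z_1,\dots,z_q)|\Big|\le q\lambda.
$$

(b) If $I$ is a set of $k$ layers, then $\log|A|-\E_I\log|A|$ has $L^{\log N}$ norm at most $\lambda\sqrt k$, and absolute value at most $\lambda\sqrt k$ w.o.p.

(c) For $q=1$ and every $z$ we have $\E\log|A|\ge\E\log|A(z)|-C_0$, for a constant $C_0\ge0$.
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_m$ be complex numbers, not all zero. Let $\xi_j$ be independent copies of $\xi$, and set $X:=\log|\sum_jc_j\xi_j|-\max_j\log|c_j|$. Conditioning on all weights except the one with the largest coefficient gives $\PP(X\le-t)\le Ce^{-at}$. A union bound gives $\PP(X\ge t)\le Cm^{1+a}e^{-at}$. Hence $\E X\ge-C$ and $\|X\|_p\le C(p+\log m)$. The case $m=1$ shows that $\log|\xi|$ has exponential tails.

For a fixed layer $u$ we have $A=\sum_zc_z\xi(u,z)$ and $A(z)=c_z\xi(u,z)$. The coefficients do not depend on layer $u$, and polynomially many of them are non-zero. This proves (c), and (a) for $q=1$. For general $q$, apply the case $q=1$ to $A$ and to the polynomially many path sums obtained by stopping the paths at a given site. Then cut at $u_q,u_{q-1},\dots,u_1$ in turn.

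For (b), condition on the layers outside $I$ and reveal the others one at a time. By the bound on $X$, each martingale difference has conditional $L^p$ norm at most $C(p+\log N)$. So~\eqref{eq:ros} with $p=\log N$ bounds the $L^p$ norm by $C\sqrt k(\log N)^2$. Markov's inequality finishes the proof.
\end{proof}

Iterating (c) bounds $\E\log|A|$ from below in terms of a single path. The inequality $|\sum z_j|^a\le\sum|z_j|^a$ bounds it from above. Together with (b), this gives the polynomial moment bounds that we need.

\subsection{The cost of a displacement}

Let $m_k(r):=\E L_{0,k}(0,r)$ and $m_k^*:=\max_rm_k(r)$. By Lemma~\ref{lma:sums}(c),
\begin{equation}\label{eq:super}
m_{k+k'}(r+r')\ge m_k(r)+m_{k'}(r')-C_0.
\end{equation}
Since $m_k^*\le Ck$, the limit $\mu:=\lim m_k^*/k$ exists and is finite, and $m_k^*\le\mu k+C_0$. Multiplying the weights by $e^{-\mu}$ preserves~\eqref{eq:H}, so \emph{we assume from now on that $\mu=0$}. We call $\kappa_k(r):=-m_k(r)$ the \emph{cost} of the displacement $r$ in time $k$. It is $+\infty$ if $r$ cannot be reached.

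\begin{lemma}\label{lma:cost}
We have $\kappa_k(r)=\kappa_k(-r)\ge-C_0$, and $\kappa_k(0)\le C\lambda\sqrt k$ for even $k\le N$. Moreover, w.o.p., for all $s<t$ and all $x,y$ with $\kappa_{t-s}(y-x)<\infty$,
\begin{equation}\label{eq:unif}
\big|L_{s,t}(x,y)+\kappa_{t-s}(y-x)\big|\le\lambda\sqrt{t-s}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is clear, and~\eqref{eq:unif} is Lemma~\ref{lma:sums}(b). Take $N=2k$, cut $Z_{0,2k}(0,r)$ at time $k$ and apply~\eqref{eq:unif}. This gives $m_{2k}^*\le2m_k^*+C\sqrt k(\log2k)^3$ for all $k$. Summing over repeated doublings, and using $\mu=0$, we get $m_k^*\ge-C\sqrt k(\log 2k)^3$. Finally $m_{2k}(0)\ge2m_k^*-C_0$, by~\eqref{eq:super} with $r'=-r$.
\end{proof}

\subsection{The main variance bound}

Set
$$
D:=\big\lfloor e^{\sqrt{\log N}/11}\big\rfloor,\qquad K:=D^{18},\qquad\ell_j:=2\lceil N^{1/4}\rceil K^j.
$$
Thus $D$ exceeds every power of $\lambda$ and is smaller than every power of $N$. Let $J$ be maximal with $\ell_J\le\sqrt N$. Then $J\ge\frac{11}{72}\sqrt{\log N}-2$, so that $2^{-J}\le C/D$. Let $n_0$ be the smallest multiple of $\ell_J$ that is at least $N^{3/4}$.

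A function $g:\Z^d\to(0,\infty)$ is \emph{regular} if
\begin{equation}\label{eq:reg}
\log g(y+r)-\log g(y)\le\tfrac12\kappa_k(r)+\lambda\quad\text{for all }y,r\text{ and }1\le k\le\sqrt N.
\end{equation}
Constant functions are regular. Fix a regular $g$, a non-zero $f$ supported in $[-N,N]^d$, and $n_0\le n\le N$. Let
\begin{equation}\label{eq:F}
F:=\log\Big|\sum_{x,y}f(x)\,\xi(0,x)\,Z_{0,n}(x,y)\,g(y)\Big|.
\end{equation}
By scaling we may take $\max|f|=g(0)=1$, so that $F$ has polynomially bounded moments.

\begin{prop}\label{prop:var}
We have $v\big((0,n_0]\big)\le C\lambda^4n_0/D$, uniformly in $f$, $g$ and $n$.
\end{prop}

Fix $j<J$ and write $\ell=\ell_j$. We partition $(0,n_0]$ into $m:=n_0/\ell$ \emph{slabs} of length $\ell$, and into \emph{windows} of $K$ slabs each. For a slab $I$, the projection $P_I$ refers to the window containing it.

\begin{prop}\label{prop:first}
For every $j<J$ we have $\sum_I\|P_IF\|^2\le C\lambda^4n_0/D$, where the sum runs over all slabs.
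\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:var}, given Proposition~\ref{prop:first}]
Let $V_j$ be the sum of $v(I)$ over the partition of $(0,n_0]$ into intervals of length $\ell_j$. Lemma~\ref{lma:sums}(b) gives $V_0\le\lambda^2n_0$. Lemma~\ref{lma:trap} gives $V_{j+1}\le V_j/2+C\lambda^4n_0/D$, and also $v((0,n_0])\le V_J$. The result follows since $2^{-J}\le C/D$.
\end{proof}

The next two sections prove Proposition~\ref{prop:first}. They use the parameters
$$
S:=\lambda\sqrt\ell,\qquad T:=D^4S,\qquad M:=D^3,\qquad Q:=D^4,
$$
and the width
\begin{equation}\label{eq:w}
w:=\max\big\{|r|_\infty:\kappa_k(r)\le2T\text{ for some }1\le k\le\ell\big\}.
\end{equation}
Taking $k=1$ shows that $w\ge1$. Fix a pair $(k_*,r_*)$ attaining the maximum. Since $\ell\ge N^{1/4}$, errors of order $(M+\log N)\lambda$ are much smaller than $S$.

We also need the forward and backward profiles
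$$
\alpha_t(y):=\log\Big|\sum_xf(x)\xi(0,x)Z_{0,t}(x,y)\Big|,\qquad\beta_t(x):=\log\Big|\sum_yZ_{t,n}(x,y)g(y)\Big|.
$$
By Lemma~\ref{lma:sums}(a), w.o.p., for all $0\le t_0<\dots<t_q\le n$,
\begin{equation}\label{eq:cut}
\Big|F-\max_{z_0,\dots,z_q}\Big\{\alpha_{t_0}(z_0)+\sum_{i=1}^qL_{t_{i-1},t_i}(z_{i-1},z_i)+\beta_{t_q}(z_q)\Big\}\Big|\le(q+1)\lambda.
\end{equation}
The analogous statements hold with $\alpha_t(y)$, $\beta_t(x)$ or $L_{s,t}(x,y)$ in place of $F$. We refer to all of them as \emph{cutting}.

\section{Shifting a window}\label{sec:shift}

For a set $I$ of layers, let $\theta_I^r$ be the operator on random variables that replaces $\xi(t,x)$ by $\xi(t,x+r)$ for all $t\in I$. It preserves distributions. Define the average
$$
\Theta_I:=\frac1Q\sum_{q=1}^Q\theta_I^{2qr_*}.
$$

\begin{lemma}\label{lma:shift}
For every window $W$ we have $\|F-\Theta_WF\|^2\le CKS^2/D$.
\end{lemma}

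\begin{proof}
Write $W=(s,t]$ and $k=k_*$. Insert $k$ fresh layers just before $W$, and another $k$ just after it. Let $F^+$ be the quantity~\eqref{eq:F} in this environment of length $n+2k$.

We first bound $\E F^+$. It is unchanged if the $2k$ layers are placed after time $n$ instead. Do so, and cut at times $n$, $n+k$ and $n+2k$. By~\eqref{eq:unif} and~\eqref{eq:reg}, each of the last two pieces satisfies
$$
L(y,y')+\log g(y')-\log g(y)\le-\tfrac12\kappa_k(y'-y)+S+\lambda\le3S
$$
w.o.p. Since $\max_y\{\alpha_n(y)+\log g(y)\}\le F+\lambda$ w.o.p., we obtain
\begin{equation}\label{eq:ins}
\E F^+\le\E F+CS.
\end{equation}

Next let $r=\pm r_*$. By cutting, w.o.p.\ there are $x,y$ with
$$
\theta_W^rF\le\alpha_s(x)+L_{s,t}(x+r,y+r)+\beta_t(y)+2\lambda.
$$
In the longer environment, cross the first inserted piece from $x$ to $x+r$, and the second from $y+r$ to $y$. By~\eqref{eq:unif}, each crossing contributes at least $-2T-S$. Cutting $F^+$ at the four ends of these pieces shows that $F^+-\theta_W^rF+5T\ge0$ w.o.p. By~\eqref{eq:ins} this variable has mean at most $6T$, and hence $L^1$ norm at most $7T$. Comparing the two signs gives
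$$
\|\theta_W^{2r_*}F-F\|_1=\|\theta_W^{r_*}F-\theta_W^{-r_*}F\|_1\le14T.
$$
By the triangle inequality, $\|\Theta_WF-F\|_1\le14QT$.

Finally, $F$ and its shifts all have the conditional mean $\E_WF$. By Lemma~\ref{lma:sums}(b), $|\Theta_WF-F|\le2\sqrt KS$ w.o.p. Hence $\|\Theta_WF-F\|^2\le CQT\sqrt KS=CD^{17}S^2$, which is the claim.
\end{proof}

\section{Localising the dependence on a slab}\label{sec:local}

We now show that $\Theta_WP_IF$ is small on average. Partition each window into \emph{blocks} of $M$ slabs. A \emph{skeleton} for the block $B=(s,s+M\ell]$ is a sequence of sites $z=(z_0,\dots,z_M)$. Its value is
$$
\Phi_B(z):=\alpha_s(z_0)+\sum_{i=1}^ML_{s+(i-1)\ell,\,s+i\ell}(z_{i-1},z_i)+\beta_{s+M\ell}(z_M).
$$
A step from $x$ to $y$ is \emph{good} if $\kappa_\ell(y-x)\le T$, and a skeleton is good if all its steps are. Good steps satisfy $|y-x|_\infty\le w$. The zero step is good by Lemma~\ref{lma:cost}, since $\ell$ is even.

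\subsection{Good skeletons}

Let $p_B$ be the probability that no good skeleton satisfies $\Phi_B(z)\ge F-S$.

\begin{lemma}\label{lma:good}
Summing over all blocks, $\sum_Bp_B\le Cm/D^4$.
\end{lemma}

\begin{proof}
All inequalities in this proof hold w.o.p. We choose sites $z_0,\dots,z_m$ at the times $0,\ell,\dots,n_0$ by repeated bisection. First let $(z_0,z_m)$ maximise $\alpha_0(x)+L_{0,n_0}(x,y)+\beta_{n_0}(y)$, which is then at least $F-2\lambda$. Whenever $z_i$ and $z_{i'}$ are consecutive chosen sites with $i'-i\ge2$, let $h=\lfloor(i+i')/2\rfloor$ and let $z_h$ maximise $L_{i\ell,h\ell}(z_i,\cdot)+L_{h\ell,i'\ell}(\cdot,z_{i'})$. By cutting, each such split lowers the total by at most $\lambda$.

We claim that the restriction of this sequence to any block $B$ has value at least $F-S$. Perform only the splits of intervals that contain a slab of $B$. At most $M$ of these intervals lie inside $B$, and at most two in each generation do not. The outcome consists of the slabs of $B$ and $O(\log N)$ further intervals, and its total is at least $F-C(M+\log N)\lambda$. By cutting, the terms before and after $B$ can be replaced by the corresponding values of $\alpha$ and $\beta$, at a loss of $C\lambda\log N$. This proves the claim.

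It remains to count the steps that are not good. Write $\kappa^i:=\kappa_\ell(z_i-z_{i-1})$. Performing all splits and using~\eqref{eq:unif}, we get
\begin{equation}\label{eq:up}
F\le\alpha_0(z_0)+\beta_{n_0}(z_m)-\sum_i\kappa^i+CmS.
\end{equation}
By cutting at time $n$, there is $\rho$ with
$$
\beta_{n_0}(z_m)\le L_{n_0,n}(z_m,z_m+\rho)+\log g(z_m+\rho)+\lambda.
$$
Consider instead the route through $(0,z_0)$, $(n_0,z_0)$ and $(n,z_0+\rho)$. By Lemma~\ref{lma:cost}, its first piece contributes at least $-C\lambda\sqrt N$, and its second at least $L_{n_0,n}(z_m,z_m+\rho)-2\lambda\sqrt N$. Applying~\eqref{eq:reg} to each of the $m$ steps gives $\log g(z_0+\rho)\ge\log g(z_m+\rho)-\sum_i(\kappa^i/2+\lambda)$. Since $\lambda\sqrt N\le mS$, cutting yields
\begin{equation}\label{eq:low}
F\ge\alpha_0(z_0)+\beta_{n_0}(z_m)-\frac12\sum_i\kappa^i-CmS.
\end{equation}
Together,~\eqref{eq:up} and~\eqref{eq:low} give $\sum_i\kappa^i\le CmS$. As $\kappa^i\ge-C_0$, at most $CmS/T=Cm/D^4$ steps are not good. Every block without such a step has a good skeleton of value at least $F-S$. Taking expectations proves the lemma.
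\end{proof}

\subsection{Good steps are local}

\begin{lemma}\label{lma:local}
Let $I=(s,t]$ be a slab, and let the step from $x$ to $y$ be good. There is a random variable $\hat L_I(x,y)$ that depends only on the weights $\xi(u,z)$ with $u\in I$ and $|z-x|_\infty\le w$, such that
$$
|\hat L_I(x,y)+\kappa_\ell(y-x)|\le2S\ \text{ always},\qquad|\hat L_I(x,y)-L_{s,t}(x,y)|\le2\ \text{ w.o.p.}
$$
\end{lemma}

\begin{proof}
Resample the weights with $|z-x|_\infty>w$, and use primes for the new environment. Exchanging one layer at a time gives
$$
Z_{s,t}(x,y)-Z'_{s,t}(x,y)=\sum_{u\in I}\ \sum_{|z-x|_\infty>w}Z_{s,u}(x,z)\Big(1-\frac{\xi'(u,z)}{\xi(u,z)}\Big)Z'_{u,t}(z,y).
$$
By~\eqref{eq:w}, every $z$ in this sum has $\kappa_{u-s}(z-x)>2T$. We apply~\eqref{eq:unif} in both environments. W.o.p.\ the first factor has modulus at most $e^{-2T+S}$, the second at most $e^\lambda$, and the third at most $e^{C_0+S}$. The sum therefore has modulus at most $e^{-2T+4S}$, whereas $|Z_{s,t}(x,y)|\ge e^{-T-S}$. So $|L_{s,t}(x,y)-L'_{s,t}(x,y)|\le1$ w.o.p.

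Let $\bar L$ be the conditional expectation of $L_{s,t}(x,y)$ given the weights that were not resampled. By Jensen's inequality, $(|L_{s,t}(x,y)-\bar L|-1)_+$ has superpolynomially small mean. Hence $|L_{s,t}(x,y)-\bar L|\le2$ w.o.p. Define $\hat L_I(x,y)$ by truncating $\bar L$ at $-\kappa_\ell(y-x)\pm2S$. By~\eqref{eq:unif}, the truncation has no effect w.o.p.
\end{proof}

\subsection{Pinning the entry point}

Many distant skeletons may be nearly tied, and then $F$ depends on a wide part of each slab. We break such ties by adding noise at the entrance of a block.

\begin{lemma}\label{lma:pin}
For every block $B$ in a window $W$,
$$
\sum_{I\subseteq B}\|\Theta_WP_IF\|^2\le CMS^2\big(\lambda^2/D+p_B\big).
$$
\end{lemma}

\begin{proof}
Let $U(x)$ be the maximum of $\Phi_B(z)$ over good skeletons with $z_0=x$, computed with $\hat L$ in place of $L$ in all $M$ slabs. It is finite for a finite non-empty set of sites $x$, and we consider only these. Let $\eta(x)$ be independent exponential variables of mean one, regarded as an extra layer outside $W$. Put $R:=DS$ and
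$$
\tilde F:=\max\Big\{\max_x\big(U(x)+R\eta(x)\big),\ F-R\Big\}.
$$
W.o.p.\ we have $\max U\le F+S$, by~\eqref{eq:cut} and Lemma~\ref{lma:local}, and $\max\eta\le\lambda$. So $|\tilde F-F|\le2R\lambda$ w.o.p. Since the $P_I$ have orthogonal ranges,
\begin{equation}\label{eq:pert}
\sum_{I\subseteq B}\|\Theta_WP_I(F-\tilde F)\|^2\le\|F-\tilde F\|^2\le CR^2\lambda^2=CMS^2\lambda^2/D.
\end{equation}
Fix a slab $I\subseteq B$ and let $G:=\tilde F-\E_I\tilde F$. Shifting layers that are integrated out has no effect, so $\Theta_WP_I\tilde F=\E_{W\setminus I}\Theta_IG$. In view of~\eqref{eq:pert}, it suffices to show that
\begin{equation}\label{eq:goal}
\|\Theta_IG\|^2\le CS^2(1/D+p_B).
\end{equation}

Let $\mathcal G$ be generated by $\eta$ and the weights outside $I$. Define $U^0$ like $U$, but with $\hat L_I(x,y)$ replaced by $-\kappa_\ell(y-x)$, and let $F^0:=\E_IF$. Both are $\mathcal G$-measurable. We have $|U-U^0|\le2S$ always, and $|F-F^0|\le S$ w.o.p. Let $x_0$ maximise $U^0+R\eta$. Let $\Omega\in\mathcal G$ be the event that this maximum exceeds the values at all other sites by more than $4S$, and is at least $F^0-R+4S$.

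We bound the probability that $\Omega$ fails. Condition on everything except $\eta(x)$, and on $x_0=x$. By lack of memory, the margin of $x$ is then at most $4S$ with probability at most $4S/R=4/D$. Next, suppose that some good skeleton has value at least $F-S$. Then w.o.p.\ $\max U^0\ge F^0-5S$, which implies the second requirement. Therefore
$$
\PP(\Omega^c)\le5/D+p_B.
$$

On $\Omega$ the maximiser of $U+R\eta$ is $x_0$, whatever the weights in $I$, and
$$
0\le\tilde F-U(x_0)-R\eta(x_0)\le(F-F^0-2S)_+.
$$
The right-hand side vanishes w.o.p. On $\Omega^c$ we use instead that $\tilde F$ is within $\max\{2S,|F-F^0|\}$ of a $\mathcal G$-measurable variable. Setting $X:=\mathbf 1_\Omega\big(U(x_0)-\E_IU(x_0)\big)$, we conclude that
\begin{equation}\label{eq:GX}
\|G-X\|^2\le CS^2(1/D+p_B).
\end{equation}

Given $\mathcal G$, the variable $X$ is centred and bounded by $4S$. It depends only on the weights in $I$ within distance $Mw$ of $x_0$. Since $|r_*|_\infty=w$, the shifts $\theta_I^{2qr_*}X$ and $\theta_I^{2q'r_*}X$ are conditionally independent when $|q-q'|>M$. Hence
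$$
\|\Theta_IX\|^2\le16S^2(2M+1)/Q\le CS^2/D.
$$
Together with~\eqref{eq:GX} this proves~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
The operators $\Theta_W$ and $P_I$ commute, so $P_IF=P_I(F-\Theta_WF)+\Theta_WP_IF$. By orthogonality,
$$
\sum_{I\subseteq W}\|P_IF\|^2\le2\|F-\Theta_WF\|^2+2\sum_{I\subseteq W}\|\Theta_WP_IF\|^2.
$$
There are $m/K$ windows and $m/M$ blocks. By Lemmas~\ref{lma:shift}, \ref{lma:good} and~\ref{lma:pin}, the total is at most
$$
CmS^2/D+CmS^2\lambda^2/D+CMS^2m/D^4\le CmS^2\lambda^2/D.
$$
This is the claim, since $mS^2=\lambda^2n_0$.
\end{proof}

\section{The point-to-line sum}\label{sec:line}

Proposition~\ref{prop:var} is uniform in $f$, which lets us pass from variance to concentration. Put $\Delta=\Delta(N):=\sqrt N\,D^{-1/3}$.

\begin{lemma}\label{lma:conc}
Let $g$ be regular and $n\le N$. Then $\log|\sum_yZ_{0,n}(0,y)g(y)|$ is within $\Delta$ of its mean w.o.p.
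\end{lemma}

\begin{proof}
Let $F$ be given by~\eqref{eq:F} with $f=\mathbf 1_{\{0\}}$. It differs from the variable in the lemma by $\log|\xi(0,0)|$, which is at most $\lambda$ in absolute value w.o.p. Reveal the layers $0,\dots,n$ in consecutive groups of $n_0+1$, the last of which may be incomplete. By Lemma~\ref{lma:sums}(b), every martingale difference has $L^{\log N}$ norm at most $\lambda\sqrt{n_0+1}$.

Suppose that a complete group starts at layer $s$, and condition on the earlier layers. Then $F$ is again of the form~\eqref{eq:F}, with layer $s$ in the role of layer $0$ and with a new $f$. By Lemma~\ref{lma:trap} and Proposition~\ref{prop:var}, the martingale difference has conditional variance at most
$$
v(\{s\})+v\big((s,s+n_0]\big)\le C\lambda^4n_0/D.
$$
An incomplete group has conditional variance at most $\lambda^2(n_0+1)$. Since $n_0\le2N^{3/4}$, inequality~\eqref{eq:ros} with $p=\log N$ gives $\|F-\E F\|_p\le C\lambda^3\sqrt{N/D}$. The lemma follows from Markov's inequality.
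\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:line}]
Let $e_n:=\E\log|Z_n|$ and take $N=2n$. By cutting, w.o.p.\ $\log|Z_{2n}|$ is within $\lambda$ of
$$
\max_y\Big\{L_{0,n}(0,y)+\log\Big|\sum_zZ_{n,2n}(y,z)\Big|\Big\}.
$$
By Lemma~\ref{lma:conc}, w.o.p.\ the second term is within $\Delta$ of $e_n$ for every $y$. Also $\max_yL_{0,n}(0,y)$ is within $\lambda$ of $\log|Z_n|$. Thus $|e_{2n}-2e_n|\le2\Delta(2n)$ for large $n$.

The same comparison and~\eqref{eq:unif} show that $e_n=m_n^*+o(n)$, so $e_n/n\to0$. As $D$ is non-decreasing in $N$, we get
$$
|e_n|\le\sum_{i\ge1}2^{1-i}\Delta(2^in)\le C\Delta(n).
$$
Combining this with Lemma~\ref{lma:conc}, we find that for $N/4\le n\le N$,
\begin{equation}\label{eq:line}
\big|\log|Z_n|\big|\le C\Delta(N)\quad\text{w.o.p.}
\end{equation}
Taking $n=N$ proves the theorem, since $\mu=0$ and $C\Delta(N)\le\varepsilon_N\sqrt N$ for large $N$.
\end{proof}

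\section{The point-to-point sum}\label{sec:point}

A fixed endpoint is not regular. We replace it by a regular penalty, which keeps the endpoint close enough to the origin for a cheap return.

\begin{proof}[Proof of Theorem~\ref{th:point}]
Let $N$ be even. The upper bound $L_{0,N}(0,0)\le C\Delta$ holds w.o.p.\ by cutting and~\eqref{eq:line}. For the lower bound, set
$$
\delta(y):=\min_{k\ge0}\big\{\kappa_k(y)+k/\sqrt N\big\},\qquad g:=e^{-\delta/2},
$$
where $\kappa_0(0)=0$ and $\kappa_0(y)=\infty$ for $y\ne0$. Then $\delta$ is finite, $\delta\ge-C_0$ and $\delta(0)\le0$. By~\eqref{eq:super} and symmetry,
$$
\delta(y)\le\delta(y+r)+\kappa_k(r)+k/\sqrt N+C_0,
$$
so $g$ is regular. Let $t:=2\lceil ND^{-1/4}\rceil$, $h:=(N-t)/2$ and
$$
Y:=\log\Big|\sum_yZ_{0,2h}(0,y)g(y)\Big|.
$$

We first show that $Y\ge-C\Delta$ w.o.p. By~\eqref{eq:line} and cutting, $\max_yL_{0,h}(0,y)\ge-C\Delta$ w.o.p. So there is a deterministic $y$ for which $L_{0,h}(0,y)\ge-C\Delta$ with probability at least $\frac12(2N+1)^{-d}$. By reflection, $L_{h,2h}(y,0)$ is an independent copy of $L_{0,h}(0,y)$. Cutting at times $h$ and $2h$ shows that $Y\ge-C\Delta$ with probability at least $N^{-C}$. By Lemma~\ref{lma:conc} this forces $\E Y\ge-C\Delta$, and then $Y\ge-C\Delta$ w.o.p.

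By cutting once more, w.o.p.\ there is a site $y$ with
$$
L_{0,2h}(0,y)-\delta(y)/2\ge-C\Delta.
$$
On the other hand, $L_{0,2h}(0,y)\le C\Delta$ by cutting and~\eqref{eq:line}. Hence $\delta(y)\le C\Delta$ and $L_{0,2h}(0,y)\ge-C\Delta$. Let $k$ attain the minimum defining $\delta(y)$. Then $\kappa_k(y)\le C\Delta$ and $k\le C\Delta\sqrt N\le t$. Moreover $k$ is even, since $y$ can be reached in $2h$ steps. By~\eqref{eq:super} and Lemma~\ref{lma:cost},
$$
\kappa_t(-y)\le\kappa_k(y)+\kappa_{t-k}(0)+C_0\le C\Delta+C\lambda\sqrt t.
$$
Now cut at time $2h$ and apply~\eqref{eq:unif} to the last $t$ layers. W.o.p.,
$$
L_{0,N}(0,0)\ge L_{0,2h}(0,y)+L_{2h,N}(y,0)-\lambda\ge-C\lambda\sqrt N\,D^{-1/8}.
$$
For large $N$ the right-hand side is at least $-\varepsilon_N\sqrt N$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ads} D.~Ahlberg, M.~Deijfen and M.~Sfragara. Chaos, concentration and multiple valleys in first-passage percolation. Preprint, 2023.

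\bibitem{am} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{alexander} K.~S. Alexander. A note on some rates of convergence in first-passage percolation. \emph{Ann. Appl. Probab.}, 3:81--90, 1993.

\bibitem{az} K.~S. Alexander and N.~Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.}, 18, 2013.

\bibitem{ab} S.~Armstrong and A.~Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

\bibitem{bls} C.~L. Baldwin, C.~R. Laumann and B.~Spivak. Sign phase transition in the problem of interfering directed paths. \emph{Phys. Rev. B}, 97:014203, 2018.

\bibitem{bss} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

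\bibitem{bks} I.~Benjamini, G.~Kalai and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.}, 31:1970--1978, 2003.

\bibitem{chatterjee} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem{cd} J.~Cook and B.~Derrida. Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights. \emph{J. Stat. Phys.}, 61:961--986, 1990.

\bibitem{des} B.~Derrida, M.~R. Evans and E.~R. Speer. Mean field theory of directed polymers with random complex weights. \emph{Comm. Math. Phys.}, 156:221--244, 1993.

\bibitem{gelfand} M.~P. Gelfand. Random walks in random media with random signs. \emph{Physica A}, 177:67--72, 1991.

\bibitem{hitczenko} P.~Hitczenko. Best constants in martingale version of Rosenthal's inequality. \emph{Ann. Probab.}, 18:1656--1668, 1990.

\bibitem{kv} A.~Kalai and S.~Vempala. Efficient algorithms for online decision problems. \emph{J. Comput. System Sci.}, 71:291--307, 2005.

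\bibitem{mk} E.~Medina and M.~Kardar. Quantum interference effects for strongly localized electrons. \emph{Phys. Rev. B}, 46:9984, 1992.

\bibitem{mksw} E.~Medina, M.~Kardar, Y.~Shapir and X.~R. Wang. Interference of directed paths in disordered systems. \emph{Phys. Rev. Lett.}, 62:941--944, 1989.

\bibitem{mm} L.~Medina-Espinosa and G.~R. Moreno Flores. Directed polymers in complex-valued random environments on the tree. arXiv:2310.02209.

\bibitem{nss} V.~L. Nguyen, B.~Z. Spivak and B.~I. Shklovskii. Tunnel hopping in disordered systems. \emph{Sov. Phys. JETP}, 62:1021, 1985.

\bibitem{su} Z.-Y. Su. A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241.

\bibitem{zhang} Y.-C. Zhang. Directed polymers with complex amplitudes. \emph{Phys. Rev. Lett.}, 62:979, 1989.

\end{thebibliography}

\end{document}
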